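\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{DSint}{Lemma 2.15 in \cite{DS}}
\newtheorem*{DSret}{Lemma 3.7 in \cite{DS}}
\newtheorem*{DSmin}{Sections 3.3--3.6 in \cite{DS}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title[The H\"older exponent of multiple-valued minimizers]{The H\"older exponent of Dirichlet minimizing and nearly minimizing multiple-valued functions}
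\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the optimal H\"older exponent of Dirichlet $(c,\alpha)$-almost minimizing $Q$-valued functions is $\min\{\alpha/2,\gamma\}$, where $\gamma$ is the infimum of the degrees of homogeneous Dirichlet minimizers. On planar domains $\gamma=1/Q$. We show that this is false in high dimension: for $Q$ large and $m\ge m(Q)$ there are homogeneous Dirichlet minimizing $Q$-valued functions on $\R^m$ of degree at most $C/Q^2$.
\end{abstract}

\maketitle

\section*{Introduction}

Functions with values in the space $\QQ_Q(\R^n)$ of unordered $Q$ tuples of points of $\R^n$ were introduced by F. J. Almgren \cite{Alm} in order to linearize area minimizing currents at their branch points. We quote his basic regularity result in the form given by C. De Lellis and E. Spadaro \cite{DS}.

\begin{thm*}
A Dirichlet minimizing $Q$-valued function on an open subset of $\R^m$ is locally H\"older continuous, with an exponent depending only on $m$ and $Q$. For $m=2$ the exponent $1/Q$ is admissible.
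\end{thm*}

\noindent The $Q$-th roots of a complex variable show that $1/Q$ cannot be improved. Minimizers given by complex varieties have exponent $1/Q$ in every dimension, being the roots of monic polynomials, and so do all two-valued minimizers \cite{Kr}. It is therefore natural to expect the exponent $1/Q$ in general. As J. Hirsch observes in \cite{Hi}, the optimal exponent for $m\geq3$ is not known.

J. Goblet and W. Zhu \cite{GZ} extended H\"older continuity to $(c,\alpha)$-almost minimizers, to $\omega$-minimizers, and to $K$-quasiminimizers with $K$ near $1$ (with any $K$ if $m=2$). P. Bouafia, T. De Pauw and C. Wang \cite{BDW} treated almost minimizers of the $p$-energy with values in a Hilbert space. For maps that are only stationary we refer to J. Hirsch and L. Spolaor \cite{HS} when $m=2$, and to the recent H\"older estimate of S. Lee \cite{Lee} when $m\ge3$. None of these works identifies the optimal exponent in higher dimension.

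Let $\gamma$ be the infimum of the degrees of non-constant homogeneous minimizers with at most $Q$ values. Our first result, Theorem \ref{reg}, is that the optimal exponent is $\min\{\alpha/2,\gamma\}$ for almost minimizers and $\gamma$ for $\omega$-minimizers. This leaves the question whether $\gamma=1/Q$. Our main result, Theorem \ref{main}, answers it in the negative:
$$\gamma\le \frac{C}{Q^2}\qquad\text{for } n\ge2 \text{ and } m\ge m(Q),$$
where $C$ is an absolute constant. Thus even exact minimizers need not be H\"older continuous with exponent $1/Q$. We do not determine $\gamma$ for $m,Q\ge3$. In particular we do not know whether $Q^{-2}$ is the true order, nor whether $\gamma<1/Q$ can occur for $m=3$.

The construction has two parts. First, a homogeneous function on $\R^2\times\R^N$ which is invariant under rotations of $\R^N$ corresponds to an eigenfunction on a branched cover of a weighted disc. We show that, for large $N$, it is minimizing as soon as the eigenfunction is conformal at the branch points and has an embedded graph. The gain from high dimension comes from Hardy's inequality, as for the equator map in \cite{JK}; compare also Lawlor's criterion \cite{La}. The weight is asymptotically Gaussian, as in the device of Perelman \cite[\S6]{Pe}. Second, we construct such a cover. Its $Q$ sheets form a closed chain, which accounts for the eigenvalue $Q^{-2}$. Each link of the chain is a surface of genus two, obtained by joining two spheres with long necks, in the spirit of Traizet's constructions of minimal surfaces \cite{Tr}.

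Section \ref{pre} collects notation and known results. Section \ref{near} treats nearly minimizing functions, and also answers a question of \cite{GZ} on the branch set of $\omega$-minimizers. Section \ref{high} proves the minimality criterion and Section \ref{small} constructs the example.

\section{Preliminaries}\label{pre}

Throughout, $m\geq2$. We write $U^m(x,r)$ for an open ball of $\R^m$, and $U_r=U^m(0,r)$.

\subsection{The Sobolev space $\mathcal Y_2(U,\QQ_Q(\R^n))$}
The space $\QQ_Q(\R^n)$ carries the metric
$$\G\Big(\sum_i[[p_i]],\sum_i[[q_i]]\Big)^2=\min_\pi\sum_i|p_i-q_{\pi(i)}|^2,$$
the minimum being over permutations. As in \cite{Alm,GZ}, $\mathcal Y_2$ denotes the Sobolev space of exponent $2$, $\Dir$ the Dirichlet integral, and $\dir$ the tangential Dirichlet integral on a sphere. The Poincar\'e--Sobolev inequality, Rellich's theorem, lower semicontinuity of $\Dir$ and Morrey's growth criterion all hold in this setting \cite[Chapter 2]{DS}.

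\begin{definition}
Let $u\in\mathcal Y_2(U_1,\QQ_Q(\R^n))$, $c>0$ and $0<\alpha<1$. For a ball $U=U^m(x,r)\subset U_1$, let $M(U)$ be the least Dirichlet integral of a function with the boundary values of $u$ on $\partial U$. We call $u$ a $(c,\alpha)$-almost minimizer, an $\omega$-minimizer or a $K$-quasiminimizer if, for all such balls, $\Dir(u;U)$ is at most
$$M(U)+cr^{m-2+\alpha},\qquad (1+\omega(r))M(U),\qquad\text{or}\qquad KM(U),$$
respectively.
\end{definition}

\subsection{Known results}

\begin{DSint}
Let $g$ and $f$ be $Q$-valued Sobolev functions on $\partial U_r$ and $\partial U_{(1-\eta)r}$. They have a common extension to the annulus between these spheres with Dirichlet integral at most
$$C\eta r\big[\dir(g;\partial U_r)+\dir(f;\partial U_{(1-\eta)r})\big]+\frac{C}{\eta r}\int_{\partial U_r}\G\big(g(x),f((1-\eta)x)\big)^2 .$$
\end{DSint}

\begin{DSret}
Let $T\in\QQ_Q(\R^n)$, and let $4\varrho$ be less than the least distance between distinct points of $T$. There is a $1$-Lipschitz retraction of $\QQ_Q(\R^n)$ onto the closed ball with center $T$ and radius $\varrho$.
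\end{DSret}

\begin{DSmin}
Let $v$ be Dirichlet minimizing in $U_1$ and not identically $Q[[0]]$. Put $D(r)=\Dir(v;U_r)$, $H(r)=\int_{\partial U_r}|v|^2$ and $I(r)=rD(r)/H(r)$.
\begin{enumerate}
\item The average of $v$ is harmonic, and subtracting it gives a minimizer.
\item $I$ is nondecreasing, and $\frac{d}{dr}\log(r^{1-m}H)=2I/r$.
\item If $v(0)=Q[[0]]$, there is a non-constant homogeneous minimizer of degree $I(0+)>0$.
\item A bounded sequence of minimizers in $\mathcal Y_2$ has a subsequence which converges to a minimizer, locally uniformly and locally in energy.
\end{enumerate}
\end{DSmin}

For a $2$-form $\Omega$ on $\R^2\times\R^2$ and a $2\times2$ matrix $A$, let $\Omega[A]$ be the value of $\Omega$ on the vectors $(e_1,Ae_1),(e_2,Ae_2)$. The functions $A\mapsto\Omega[A]$ are exactly the affine functions of $(A,\det A)$. The graph of a Lipschitz $Q$-valued function is a current with no interior boundary \cite[Theorem 2.1]{DS2}. By Lipschitz approximation \cite[Propositions 2.5 and 4.4]{DS} it follows that
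\begin{equation}\label{stokes}
\int\sum_i d\Xi_{(x,W_i(x))}[DW_i(x)]\,dx=0
\end{equation}
for every $W\in\mathcal Y_2(U,\QQ_Q(\R^2))$, $U\subset\R^2$, and every smooth $1$-form $\Xi$ with compact support in $U\times\R^2$.

\subsection{The exponent $\gamma$}

\begin{definition}
We denote by $\gamma=\gamma(m,n,Q)$ the infimum of the positive degrees of non-constant homogeneous Dirichlet minimizing functions $\R^m\to\QQ_q(\R^n)$ with $q\le Q$.
\end{definition}

We have $0<\gamma\le1$. For $n\ge2$ it is known that $\gamma(2,n,Q)=1/Q$ \cite[Theorem 0.9]{DS} and that $\gamma(m,n,2)=1/2$ \cite[Section 2]{Kr}.

\section{Dirichlet nearly minimizing functions}\label{near}

\subsection{Regularity}

\begin{thm}\label{reg}
Let $0<\sigma<\gamma(m,n,Q)$.
\begin{enumerate}
\item If $\sigma\le\alpha/2$, every $(c,\alpha)$-almost minimizer belongs to $C^{0,\sigma}_{\rm loc}$.
\item There is $K_0=K_0(m,n,Q,\sigma)>1$ such that every $K_0$-quasiminimizer, and every $\omega$-minimizer with $\limsup_{r\to0}\omega(r)<K_0-1$, belongs to $C^{0,\sigma}_{\rm loc}$.
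\end{enumerate}
Assertion (1) fails for every $\sigma>\min\{\alpha/2,\gamma\}$, and (2) fails for every $\sigma>\gamma$.
\end{thm}

\begin{cor}
Two-valued $(c,\alpha)$-almost minimizers belong to $C^{0,\alpha/2}_{\rm loc}$ in every dimension. For $m=2$ and $n\ge2$, the supremum of the admissible exponents is $\min\{\alpha/2,1/Q\}$.
\end{cor}

\begin{lem}[Energy decay for minimizers]\label{decay}
If $\sigma<\gamma$, there is $C$ such that every minimizer with at most $Q$ values satisfies $D(r)\le Cr^{m-2+2\sigma}D(1)$ for $0<r\le1$.
\end{lem}

\begin{proof}
The estimate holds for harmonic functions. We argue by induction on $Q$, and may assume that $v$ has zero average and is not identically $Q[[0]]$.

We claim that there is $\theta>0$ such that, if $I(1)\le\sigma$, then $v$ is a sum of two minimizers with fewer values in $U_\theta$. Otherwise, take counterexamples $v_k$ with $\theta\to0$ and $H(1)=1$. They satisfy $D(1)\le\sigma$ and $H(r)\ge r^{m-1+2\sigma}$. A subsequence therefore converges to a nonzero minimizer $v_\infty$ with zero average and $I\le\sigma$. Since $\sigma<\gamma$, we have $v_\infty(0)\ne Q[[0]]$. So $v_\infty(0)$ contains two distinct points, and by uniform convergence the $v_k$ split in a fixed ball. This proves the claim.

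Let $\rho=\sup\{r\le1:I(r)\le\sigma\}$, with $\rho=0$ if the set is empty. For $\rho\le r\le1$ we have $H(r)\le r^{m-1+2\sigma}H(1)$ and $I(r)\le I(1)$, hence $D(r)\le r^{m-2+2\sigma}D(1)$. This extends to $r\geq\theta\rho$ at the cost of a constant. For $r\le\theta\rho$, use the claim in $U_\rho$ and the induction hypothesis.
\end{proof}

\begin{lem}[Energy improvement]\label{improve}
If $\sigma<\gamma$, there are $0<\theta<1/2$ and $K_0>1$ such that $\Dir(u;U_1)\le K_0M(U_1)$ implies $\Dir(u;U_\theta)\le\theta^{m-2+2\sigma}\Dir(u;U_1)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{decay} with an exponent between $\sigma$ and $\gamma$. We obtain $\theta$ such that $D(\theta)\le\frac12\theta^{m-2+2\sigma}D(1/2)$ for all minimizers. Suppose the lemma fails for a sequence $u_k$ with $K_0\to1$ and $\Dir(u_k;U_1)=1$.

There are $p>2$ and $T_k\in\QQ_Q(\R^n)$ such that $\G(u_k,T_k)$ is bounded in $L^p$. Passing to a subsequence and merging points at bounded distance, we may assume that $T_k=\sum_jQ_j[[y^j_k]]$ with $|y_k^i-y_k^j|\to\infty$ for $i\neq j$. If there is more than one cluster, compose $u_k$ with the retraction onto a ball about $T_k$ whose radius tends to infinity. This does not increase the energy density, and changes $u_k$ by $o(1)$ in $L^2$. The result is a sum of $Q_j$-valued functions $y_k^j+w_k^j$, and along a subsequence $w^j_k\to w^j$ in $L^2$. For every open set $O$,
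\begin{equation}\label{lsc}
\sum_j\Dir(w^j;O)\le\liminf_k\Dir(u_k;O).
\end{equation}
By Fatou's lemma we may choose $r\in(1/2,1)$ and a subsequence such that, on $\partial U_r$, the tangential energies of $u_k$ and $w^j$ are bounded and the $L^2$ distance from $u_k$ to $\sum_j(y_k^j+w^j)$ tends to zero.

Let $z^j$ be a minimizer in $U_r$ with boundary values $w^j$. Shrink $\sum_j(y_k^j+z^j)$ to $U_{(1-\eta)r}$ and join it to $u_k$ by Lemma 2.15 in \cite{DS}. Near minimality gives
$$\limsup_k\Dir(u_k;U_r)\le\sum_j\Dir(z^j;U_r)+C\eta$$
for every $\eta>0$. Together with \eqref{lsc}, this shows that the $w^j$ are minimizing in $U_r$ and that the energies converge in $U_r$, hence in $U_\theta$. This contradicts the choice of $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Assertion (2) follows by iterating Lemma \ref{improve} and applying Morrey's criterion. For (1), use the lemma with an exponent $\sigma'\in(\sigma,\gamma)$, and put $E(r)=r^{2-m}\Dir(u;U^m(x,r))$. If $cr^\alpha\le(1-K_0^{-1})E(r)$, the lemma applies in $U^m(x,r)$. Otherwise $E(\theta r)\le Cr^\alpha$. Hence
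$$E(\theta r)\le\max\{\theta^{2\sigma'}E(r),Cr^\alpha\},$$
and iteration gives $E(r)\le Cr^{2\sigma}$, locally uniformly in $x$.

We turn to sharpness. For a small vector $e\neq0$, the function $Q[[\,|x|^{\alpha/2}e\,]]$ has energy at most $cr^{m-2+\alpha}$ in every ball of radius $r$. It is thus an almost minimizer. If $\sigma>\gamma$, take a $q$-valued homogeneous minimizer $w$ of degree less than $\sigma$. For $|y|$ large, $w+(Q-q)[[y]]$ is minimizing in $U_1$, because Lemma 3.7 in \cite{DS} reduces any competitor to one that splits. It does not belong to $C^{0,\sigma}_{\rm loc}$.
\end{proof}

\subsection{Branch set of $\omega$-minimizer}
The branch set of $u$ is the set where the number of distinct values of $u$ is discontinuous. Its largest possible dimension for $\omega$-minimizers is left open in \cite{GZ}. It can have positive measure.

\begin{prop}
Every compact nowhere dense set $Z\subset U_1$ is the branch set of a two-valued $\omega$-minimizer with $\omega(r)=Cr^2$.
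\end{prop}

\begin{proof}
Let $f\ge0$ be smooth on $\R^m$ with zero set $Z$, and let $u=[[x_1]]+[[x_1+f]]$. In a ball of radius $r$ the minimizer is $[[x_1]]+[[x_1+\tilde f]]$, where $\tilde f$ is the harmonic replacement of $f$ \cite[Theorem 2.16]{Alm}. Its energy is at least the volume of the ball. The energy of $u$ exceeds it by $\int|\nabla(f-\tilde f)|^2\le Cr^{m+2}$.
\end{proof}

\section{Dirichlet minimizer in high dimension}\label{high}

\subsection{A weighted problem in the disc}
Let $m=N+2$ with $N\ge3$, and let $D_N=\{x\in\C:|x|<2\sqrt N\}$. For $x\in D_N$ define $\phi\in[0,\pi/2)$, $\mu$ and $\nu$ by
$$|x|=2\sqrt N\tan(\phi/2),\qquad\mu=\cos^{N-1}\phi,\qquad\nu=\cos^4(\phi/2)\in[1/4,1].$$
Up to a set of zero capacity, the unit sphere of $\C\times\R^N$ is parametrized by $(\sin\phi\;x/|x|,\ \cos\phi\;\xi)$ with $x\in D_N$ and $\xi\in S^{N-1}$. The metric in the variable $x$ is $N^{-1}\nu|dx|^2$, and the volume element is $N^{-1}\mu\nu\,dx\,d\xi$. Consequently, if $V(x)$ solves
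\begin{equation}\label{eig}
\Div(\mu\nabla V)+\lambda\mu\nu V=0,
\end{equation}
its homogeneous extension of degree $\beta$ is harmonic, where
\begin{equation}\label{beta}
\beta(\beta+N)=\lambda N,\qquad 0<\beta\le\lambda.
\end{equation}

\subsection{A criterion for minimality}

\begin{prop}\label{crit}
Fix $Q$. For each $N\ge3$, let $x:\Sigma\to D_N$ be a proper holomorphic map of degree $Q$ from a Riemann surface. Let $V:\Sigma\to\C$ be a smooth solution of \eqref{eig} with finite energy and $0<\lambda\le1$. Let $R\ge1$ be a bounded smooth function on $D_N$. Assume the following, with constants independent of $N$.
\begin{enumerate}
\item[(a)] The ramification points are bounded in number and lie over $\{|x|\le1\}$. They are the centers of disjoint coordinate discs $|w|<r_0$ in which $x=x_0+w^2$ and $V$ is bounded in each $C^k$. At $w=0$, one of $V_w,V_{\bar w}$ vanishes and the other has modulus at least $c>0$.
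\item[(b)] $|V|+|\nabla R|\le CR$, and $|\nabla_xV|\le C(r)R$ outside the discs $|w|<r$.
\item[(c)] If $p\ne p'$ have the same image $x$ and do not lie in the same disc $|w|<r$, then $|V(p)-V(p')|\ge c(r)R(x)$, where $c(r)>0$.
\end{enumerate}
Put ${\bf V}(x)=\sum_{x(p)=x}[[V(p)]]$, counting multiplicities. Then for all large $N$ the homogeneous extension $u$ of ${\bf V}$, of degree $\beta$, is Dirichlet minimizing in $\R^{N+2}$.
\end{prop}

\begin{proof}
All constants in this proof are independent of $N$. Let $S\subset D_N\times\C$ be the graph of ${\bf V}$, and let $\varrho(x,y)$ be the distance from $y$ to the support of ${\bf V}(x)$. Put $\mathcal L=\mu(|A|^2-\lambda\nu|y|^2)$. We shall construct a smooth $1$-form $\Xi$ on $D_N\times\C$ such that
\begin{equation}\label{cal}
\mathcal L-d\Xi[A]\ge-\Lambda\mu\nu\varrho^2\qquad\text{for all }x,y,A.
\end{equation}
Note that $\Xi_0=\mu\langle V,*dV\rangle$ is a smooth form on $\Sigma$, and that $d\Xi_0=\mathcal L(x,V,DV)\,dx$.

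\smallskip
\emph{Step 1: away from the ramification points.} For a local sheet $V(x)$, equation \eqref{eig} gives
$$\mathcal L-d\big(\mu\langle2y-V,*dV\rangle\big)[A]=\mu|A-DV|^2-\lambda\mu\nu|y-V|^2 .$$
Multiply this form by a cutoff in the variable $|y-V|/R$, equal to $1$ near $0$, and sum over the sheets. Call the result $\Xi_1$. Outside any prescribed discs about the ramification points, (c) allows us to make the supports disjoint. Where no cutoff equals $1$, we have $\varrho\ge cR$, $|y|\le C\varrho$ and $|d\Xi_1[A]|\le C\mu R(R+|A|)$. Therefore
\begin{equation}\label{coer}
\mathcal L-d\Xi_1[A]\ge c\mu|A-DV|^2-C\mu\varrho^2,
\end{equation}
where $DV$ is taken on a nearest sheet.

\smallskip
\emph{Step 2: near a ramification point.} Translate the corresponding point of $S$ to the origin, and conjugate $y$ if necessary, so that $V_{\bar w}(0)=0$. The lower order term of $\mathcal L$ remains a smooth function of $(x,y)$. Near the origin $S=\{x=X(y)\}$, where $X$ is smooth, $|X_y|\ge c|y|$ and $|X_{\bar y}|\le C|y|^2$.

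The function $g=V_{\bar x}=V_{\bar w}/(2\bar w)$ is smooth. Indeed, \eqref{eig} has the form $\partial_w(\sqrt\mu\,V_{\bar w})=\bar wF$ with $F$ smooth. If $\partial_wF_1=F$, then $\sqrt\mu\,V_{\bar w}-\bar wF_1$ is antiholomorphic and vanishes at $0$. We regard $g$ as a function of $y$.

Write $A\,dx=A^+dx+A^-d\bar x$ and $e=A^--g(y)$. Since $|A|^2=2\det A+4|A^-|^2$, there is a smooth $2$-form $\Omega$ with
$$\mathcal L=\Omega[A]+4\mu|e|^2 .$$
Use the coordinates $y$ and $q=x-X(y)$, and put $\dot q=I-DX(y)A$. For $y\ne0$, the matrix $A_0=DX(y)^{-1}$ satisfies $A_0^-=g(y)$. So
$$\dot q^+=-X_y(A^+-A_0^+)-X_{\bar y}\bar e,\qquad\dot q^-=-X_ye-X_{\bar y}\overline{(A^+-A_0^+)} .$$
Hence $|\dot q^-|\le C|y|(|e|+|\dot q^+|)$, and for small $y$,
\begin{equation}\label{detq}
\det\dot q\ge\tfrac14|\dot q|^2-C|y|^2|e|^2 .
\end{equation}
The graph $S$ is critical for $\int\mathcal L$, and $e=0$ along it. It is therefore critical for $\int\Omega$, which means that the coefficients of $dq_i\wedge dy_1\wedge dy_2$ in $d\Omega$ vanish on $S$. Also $\Omega$ restricts to $d\Xi_0$ on $S$. The homotopy formula for the contraction $q\mapsto tq$ thus gives a $1$-form $\Xi'$, restricting to $\Xi_0$ on $S$, with
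$$\Omega-d\Xi'=O(|q|^2)\,dy_1\wedge dy_2+\sum_{i,j}O(|q|)\,dq_i\wedge dy_j .$$
Set $\Xi_2=\Xi'-q_1dq_2-M|q|^2y_1dy_2$. Then
$$\mathcal L-d\Xi_2[A]=4\mu|e|^2+\det\dot q+M|q|^2\det A+O\big(|q|^2|A|^2+(1+M|y|)|q||\dot q||A|\big).$$
We have \eqref{detq} and $\det A\ge\frac12|A|^2-4|e|^2-C$. Choose first $M$ large and then $r_2$ small. On $\{|x|,|y|\le r_2\}$ we obtain
\begin{equation}\label{loc}
\mathcal L-d\Xi_2[A]\ge c\big(|\dot q|^2+|q|^2|A|^2\big)-C|q|^2 .
\end{equation}
By (c), after decreasing $r_2$, the other sheets are far from this set. Then $|q|\le C\varrho$ on it.

\smallskip
\emph{Step 3: cutting off in $y$.} Let $a(x,y)$ be the coefficient of $dy_1\wedge dy_2$ in $d\Xi_2$, in the coordinates $(x,y)$. At the origin $a=2\mu$. Letting $A\to\infty$ in \eqref{loc}, we may assume $\mu\le a\le2\mu-c|q|^2$. By the Poincar\'e lemma in $y$, there is a function $f$ such that the $dy$ part of $\Xi_2-df$ is
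$$b\,(y_1dy_2-y_2dy_1),\qquad b=\int_0^1t\,a(x,ty)\,dt\in(0,\mu].$$
Take a cutoff $\chi(|y|)$, supported in $|y|\le r_2/2$ and equal to $1$ for $|y|\le r_1$, with $-1\le|y|\chi'\le0$. Put
$$\Xi_3=\chi\Xi_2+f\,d\chi=\chi(\Xi_2-df)+d(\chi f).$$
The coefficient of $dy_1\wedge dy_2$ in $d\Xi_3$ is $\chi a+|y|\chi'b$, which lies in $[-\mu,2\mu-c|q|^2]$.

Restrict to the box $\{|x|\le r,\ |y|\le r_2\}$, where $r\ll r_1^2$. Where $|y|\ge r_1$, both $|q|$ and $\varrho$ are bounded below, so $\mathcal L-d\Xi_3[A]\ge c|A|^2-C\varrho^2$. With \eqref{loc}, this shows that $\Xi_3$ satisfies \eqref{cal} in the box. On the part $r/2\le|x|\le r$ it satisfies the stronger estimate \eqref{coer}. Indeed, $DX$ is invertible near $S$ there, and $|q|$ is bounded below away from $S$.

\smallskip
\emph{Step 4: patching.} Choose the supports in Step 1 thin enough to be used for $|x|\geq r/2$, and so that those of the other sheets miss the box. On $r/2\le|x|\le r$, the form $\Xi_3-\Xi_1$ restricts to zero on $S$. At points of $S$, both $\mathcal L-d\Xi_1[A]$ and $\mathcal L-d\Xi_3[A]$ vanish to second order at $A=DV$. Thus $d(\Xi_3-\Xi_1)$ is there a multiple of $d\xi_1\wedge d\xi_2$, where $\xi=y-V(x)$. The homotopy formula in $\xi$ gives a function $f_1$, which we take supported near $S$, such that
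$$\Xi_3-\Xi_1-df_1=O(|\xi|)\,d\xi+O(|\xi|^2)\qquad\text{near }S.$$
Let $\eta(x)$ be a cutoff supported in $|x|<r$ and equal to $1$ for $|x|\le r/2$. Define $\Xi=\eta\Xi_3+(1-\eta)\Xi_1+f_1d\eta$ in each box, and $\Xi=\Xi_1$ elsewhere. In a box,
$$d\Xi=\eta\,d\Xi_3+(1-\eta)\,d\Xi_1+d\eta\wedge(\Xi_3-\Xi_1-df_1).$$
The last term, evaluated at $A$, is $O(\varrho|A-DV|+\varrho^2)$ and is absorbed by \eqref{coer}. This proves \eqref{cal}.

\smallskip
\emph{Step 5: integration.} Let $W$ be a $Q$-valued function of finite weighted energy on $D_N$. Near $\partial D_N$ the form $\Xi$ involves only $dx$ and is $O(\mu R^2)$. So \eqref{stokes} holds for $\Xi$, by a cutoff. Since $\sum_i\varrho(x,W_i)^2\le\G(W,{\bf V})^2$, inequality \eqref{cal} gives
\begin{equation}\label{slice}
\int_{D_N}\big(|DW|^2-\lambda\nu|W|^2\big)\mu\ge-\Lambda\int_{D_N}\G(W,{\bf V})^2\mu\nu .
\end{equation}
For $W={\bf V}$ both sides vanish.

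Let $v$ have the boundary values of $u$ on $\partial U_1$, and write $v=r^\beta W$ in polar coordinates. An integration by parts in $r$, together with \eqref{beta}, gives
$$\Dir(v;U_1)-\Dir(u;U_1)=\int_0^1r^{N-1+2\beta}\int_{S^{m-1}}\big(|D_SW|^2-\lambda N|W|^2+r^2|\partial_rW|^2\big)\,dr .$$
Apply \eqref{slice} for each fixed $r$ and $\xi\in S^{N-1}$. The function $\G(W,{\bf V})$ vanishes at $r=1$, and its radial derivative is bounded by $|\partial_rW|$. By Hardy's inequality the right side is therefore at least
$$\Big(\frac{(N+2\beta)^2}{4}-\Lambda N\Big)\int_0^1r^{N-1+2\beta}\int_{S^{m-1}}\G(W,{\bf V})^2\,dr .$$
This is nonnegative for $N\ge4\Lambda$.
\end{proof}

\section{Dirichlet minimizer of small degree}\label{small}

This section is devoted to the following theorem.

\begin{thm}\label{main}
There are absolute constants $C$ and $Q_0$ with the following property. For every $Q\ge Q_0$ and all $m\ge m(Q)$, there is a non-constant Dirichlet minimizing function $u:\R^m\to\QQ_Q(\R^2)$ which is homogeneous of degree $\beta\in(0,C/Q^2]$. In particular $\gamma(m,n,Q)\le C/Q^2$ for all $n\ge2$.
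\end{thm}

The eigenfunction will be approximately $\exp(ih/Q+\psi/Q^2)$, where $h$ and $\psi$ are functions on a fixed surface of genus two. We first build $h$ and $\psi$.

\subsection{The junction}
Let $\ell=(\sqrt{13}-1)/3$, so that $3\ell^2+2\ell=4$. Let $k=\sqrt{1-\ell^2}$, and note that $4k^2=1-(1-\ell)^2$. Put
$$a_1=2k-i\ell,\qquad a_2=k+i,\qquad a_3=-k-i(1-\ell),\qquad n_0=(2-\ell)/3 .$$
The numbers $|a_j|^2$ are $2\ell$, $(2\ell+2)/3$ and $2-2\ell$, and are distinct. One checks that $\re(a_i\bar a_j)=-n_0$ for $i\ne j$. So the vectors $(a_j,\sqrt{n_0})\in\R^3$ are orthogonal, and the weights $\kappa_j=n_0/(n_0+|a_j|^2)$ satisfy
\begin{equation}\label{mom}
\sum\kappa_j=1,\qquad\sum\kappa_ja_j=\sum\kappa_ja_j^2=0,\qquad\kappa_j|a_j|^2=n_0(1-\kappa_j).
\end{equation}
The vector $(\kappa_j\im a_j)$ is orthogonal to $(1,1,1)$ and to $(\re a_j)=k(2,1,-1)$. The vector $(\kappa_j)$ is orthogonal to the latter. Multiply the $a_j$ by a suitable positive constant, and $n_0$ by its square. With $\vartheta=\kappa_3$ we then have
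$$\kappa_j\im a_j=-v_j,\qquad\kappa_j=n_j+\vartheta v_j,\qquad (v_j)=(2,-3,1),\quad(n_j)=(-1,2,0).$$
The vectors $(n_j,v_j)$ are primitive and generate $\Z^2$.

The \emph{junction} is the Riemann sphere without the three points $1/a_j$. On it we define
\begin{gather*}
f=-\sum\kappa_j\log(1-a_jz),\qquad F=-\sum\kappa_ja_j\log(1-a_jz),\\
G=\frac12\sum\kappa_j|a_j|^2\log|1-a_jz| .
\end{gather*}
By \eqref{mom},
$$f'=zF'=\frac{a_1a_2a_3\,z^2}{\prod(1-a_jz)} .$$
The only critical point of $f$ is thus $z=0$. Near it we use a coordinate $w$ with $f=w^3/3$. The set $\{\re f\le-1\}$ is a disc about $\infty$, the \emph{cap}, on which $e^f$ is a coordinate. The set $\{\re f\ge1\}$ consists of three half cylinders, with coordinates $f\bmod2\pi i\kappa_j$. On the $j$-th of these,
$$F=a_jf+\text{const}+O(e^{-\re f}),\qquad G=-\tfrac12|a_j|^2\re f+\text{const}+O(e^{-\re f}).$$
The periods of $(\im f-\vartheta\re F,\ \re F)$ around it are $2\pi(n_j,v_j)$.

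\begin{lem}\label{junction}
The map $(\re f,\ \im f-\vartheta\re F,\ \re F,\ G)$ from $\C\setminus\{1/a_j\}$ to $\R\times(\R/2\pi\Z)^2\times\R$ is injective.
\end{lem}

\begin{proof}
Suppose $z\ne z'$ have the same image, and put $E_j=(1-a_jz)/(1-a_jz')\ne1$. Since the periods generate $(2\pi\Z)^2$, we can choose logarithms $d_j$ of $E_j$ with
$$\sum\kappa_jd_j=0,\qquad\re\sum\kappa_ja_jd_j=0,\qquad\re\sum d_j=0 .$$
The last relation uses $G(z)=G(z')$ and \eqref{mom}. These relations do not depend on the scaling of the $a_j$, so we compute with the original values. The first gives $d_j=\xi\re a_j+\eta\im a_j$ with $\xi,\eta\in\C$. The second gives $\re\xi=\im\eta$, and the third gives $\re\xi=0$. So for some real $t$ and $\sigma$,
$$(d_1,d_2,d_3)=\big(2it-\ell\sigma,\ it+\sigma,\ -it-(1-\ell)\sigma\big).$$
Let $e_j=\kappa_ja_j^2$. As $(E_j-1)^{-1}=(a_j^{-1}-z')/(z'-z)$, we get $\sum e_j(E_j-1)^{-1}=0$ from \eqref{mom}. Clear denominators, using $\sum e_j=0$ and $\sum d_j=2it$. This yields $\sum e_j\cosh(d_j-it)=0$, that is, $e_1Z_1+e_3Z_3=0$ with
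$$Z_1=\cosh\sigma-\cosh(\ell\sigma-it),\qquad Z_3=\cosh\sigma-\cosh((1-\ell)\sigma+2it).$$
Put $\varphi_1=\arcsin\ell$ and $\varphi_3=\arcsin(1-\ell)$. A computation gives
$$\cos\arg(-e_3/e_1)=1-\frac{2n_0^2}{|a_1|^2|a_3|^2}=n_0=2k^2-\ell(1-\ell)=\cos(\varphi_1+\varphi_3).$$
Thus $|\arg(-e_3/e_1)|=\varphi_1+\varphi_3\in(0,\pi/2)$.

If $\sigma=0$, then $Z_1$ and $Z_3$ are real and hence vanish. This gives $E_2=1$, a contradiction. If $\sigma\ne0$, the point $\cosh(\ell\sigma-it)$ lies on the ellipse with semi-axes $\cosh\ell\sigma$ and $|\sinh\ell\sigma|$. The tangents to this ellipse from the exterior point $\cosh\sigma$ make an angle with the real axis whose sine is $\sinh\ell\sigma/\sinh\sigma<\ell$. So $Z_1\neq0$ and $|\arg Z_1|<\varphi_1$. Likewise $Z_3\neq0$ and $|\arg Z_3|<\varphi_3$. This contradicts $Z_1/Z_3=-e_3/e_1$.
\end{proof}

We say that a pair $(h,\psi)$ of real functions is \emph{transverse} at $w=0$ if
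$$h=h(0)+\re(Aw^2)+O(|w|^3),\qquad\psi=\psi(0)+\re(Bw)+O(|w|^2),$$
with $B\neq0$ and $A/B^2\notin\R$. This does not depend on the holomorphic coordinate. The pairs $(\pm\re F,G)$ are transverse. Indeed, in the coordinate $z$ we have $B=-\frac12n_0\sum a_j<0$ and $2A=\pm a_1a_2a_3$, while $\im(a_1a_2a_3)$ is a positive multiple of $-(1-\ell)(2k^2+\ell)-k^2(2-\ell)<0$.

\begin{lem}\label{local}
Let $(h_i,\psi_i)$ converge in $C^2$ near $0$ to a transverse pair, and let $0\le\eps_i\to0$. Assume that $\partial_wh_i$ vanishes at a point of modulus $o(\eps_i)$, and let $b_i=-\eps_i^2B^2/(4A^2)+o(\eps_i^2)$. Then there are no sequences $w_i\ne w_i'$ tending to $0$ at which $w^3/3-b_iw$ takes equal values and for which
$$\psi_i(w_i)-\psi_i(w_i')=o(|w_i-w_i'|),\qquad h_i(w_i)-h_i(w_i')=o(\eps_i|w_i-w_i'|).$$
When $\eps_i=0$, the terms $o(\cdot)$ containing $\eps_i$ are understood to be zero.
\end{lem}

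\begin{proof}
Put $\xi=w_i+w_i'$, $\eta=w_i-w_i'$ and $M=|\xi|+|\eta|+\eps_i$. The three conditions give
$$3\xi^2+\eta^2+3\eps_i^2\frac{B^2}{A^2}=o(M^2),\qquad\re(B\eta)=o(|\eta|),\qquad\re(A\xi\eta)=o(M|\eta|).$$
Along a subsequence, $(\xi,\eta,\eps_i)/M\to(\xi_0,\eta_0,\eps_0)\ne0$ and $\eta/|\eta|\to\pm i|B|/B$. Hence $\eta_0\in i\R/B$ and $\xi_0\in\R B/A$. The first relation becomes $t_1B^2/A^2=t_2/B^2$, with $t_1,t_2\ge0$ not both zero. This forces $A/B^2\in\R$.
\end{proof}

\subsection{The cell}
For small $b\in\C$, we deform $f$ near $z=0$ by subtracting $bw$ times a fixed cutoff. We give the junction the conformal structure for which the new function is holomorphic. Near $0$ the coordinate $w$ is still holomorphic, and $f=w^3/3-bw$ has critical points $\pm\sqrt b$.

Let $L$ be large, $|\tau|\le1/4$ and $t=L(1+\tau)$. Put $M_j=\lfloor L\re a_j/2\pi\rfloor$ and
$$t_j=t+2\pi i(\vartheta M_j-\lfloor\vartheta M_j\rfloor).$$
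Take a lower junction with parameter $b_1$ and an upper junction with parameter $b_2$. Fix a path from $0$ into each half cylinder, and continue $f$ along it. Truncate the half cylinders, and identify points $z,z'$ of the two $j$-th cylinders when $f(z)+f(z')\equiv t_j\bmod2\pi i\kappa_j$. We obtain a compact Riemann surface $Y$ of genus two, the \emph{cell}.

On $Y$ there is a multiple-valued function $\zeta=s+i\theta$, equal to $f$ on the lower junction, with $d\zeta=-df$ on the upper one. Its real part $s$ is single-valued. It tends to $-\infty$ and $+\infty$ at the centers $P_0$ and $P_\infty$ of the two caps. Let $C_j$ be the path joining the two points $z=0$ through the $j$-th cylinder, made of the fixed paths and a straight segment, along which $\int d\zeta=t_j$.

Let $h:Y\to\R/2\pi\Z$ be the harmonic function with period $2\pi v_j$ around the $j$-th cylinder and period $2\pi(M_i-M_j)$ along $C_i-C_j$, normalized by $h(P_\infty)=0$. Then $\theta-\vartheta h$ is also a well defined function to $\R/2\pi\Z$. With $E=\int_Y|\nabla h|^2$, let $\psi$ solve
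$$\Delta\psi=|\nabla h|^2-\tfrac12E(\delta_{P_0}+\delta_{P_\infty}).$$
Finally define $\mathcal F_L(\tau,b_1,b_2)=(J^0,S^0_1,S^0_2)\in\C^3$ by
$$J^0=4\int_{\{s=L/2\}}h_\zeta^2\,d\theta,\qquad S^0_k=h_w(\sqrt{b_k})^2+h_w(-\sqrt{b_k})^2,$$
where $S_k^0$ is computed on the $k$-th junction.

\begin{prop}\label{cell}
There are $L$ and a closed ball $\mathcal B\subset\C^3$ about the origin such that $\mathcal F_L$ does not vanish on $\partial\mathcal B$ and has nonzero degree. At every zero of $\mathcal F_L$ in $\mathcal B$:
\begin{enumerate}
\item $b_1=b_2=0$, and $(h,\psi)$ is transverse at both points $w=0$;
\item the map $(s,\ \theta-\vartheta h,\ h,\ \psi)$ is injective on $Y\setminus\{P_0,P_\infty\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Give $Y$ a conformal metric which equals $|d\zeta|^2$ on the three cylinders and has bounded geometry, uniformly in the parameters. For any function $\xi$ on $Y$,
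\begin{equation}\label{grad}
\sup|\nabla\xi|\le C\big(\|\Delta\xi\|_1+\|\Delta\xi\|_\infty\big),
\end{equation}
with $C$ independent of $L$. To see this, let $M=\sup|\nabla\xi|$, and let $O$ be a unit ball about a point where it is attained. Interior estimates give $M^2\le C\int_O|\nabla\xi|^2+C\|\Delta\xi\|_\infty^2$. Testing $\Delta\xi$ with the truncation of $\xi$ between its extreme values on $O$ gives $\int_O|\nabla\xi|^2\le2M\|\Delta\xi\|_1$.

\smallskip
\emph{Step 1: the degree.} Define $a_j(\tau)$ by
$$\im a_j(\tau)=\im a_j,\qquad\re\big((1+\tau)a_j(\tau)\big)=\re a_j.$$
By \eqref{mom}, $\sum\kappa_ja_j(\tau)=0$ and $\sum\kappa_ja_j(\tau)^2=-2n_0\bar\tau+O(|\tau|^2)$. On the junction with parameter $b$ there is a unique meromorphic form with simple poles at the three punctures only, asymptotic to $a_j(\tau)\,df$ there. Let $h_{\tau,b}$ be the real part of its primitive. It depends smoothly on $(\tau,b)$, and $h_{0,0}=\re F$.

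Glue $dh_{\tau,b_1}$ and $-dh_{\tau,b_2}$ in the middle of the cylinders. The resulting closed form has integral $2\pi M_j+O(1)$ along $C_j$. We correct its periods by adding, on each cylinder, the differential of a function of $s$ with slope $O(1/L)$, linear except near the two ends. By \eqref{grad}, the corrected form differs from $dh$ by $O(1/L)$ uniformly. Hence $\mathcal F_L$ converges uniformly to a map $\mathcal F_\infty$, which is computed from $h_{\tau,b}$. Since $\partial_wh_{0,0}=Aw+O(w^2)$,
$$\mathcal F_\infty=\big(-4\pi n_0\bar\tau,\ 2A^2b_1,\ 2A^2b_2\big)+O(|\tau|^2+|b_1|^2+|b_2|^2).$$
Choose $\mathcal B$ so small that the origin is the only zero of $\mathcal F_\infty$. We also require that $\partial_wh_{\tau,b}$ have exactly one zero in a fixed disc containing $\pm\sqrt b$. For large $L$ the degree of $\mathcal F_L$ is $\pm1$, the function $h_w$ also has exactly one zero in each of the two discs, and the zeros of $\mathcal F_L$ tend to the origin.

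Consider such a zero. The form $h_\zeta^2\,d\zeta$ has poles only at the points $\pm\sqrt{b_k}$. Since $J^0=0$, the sum of its residues on each junction vanishes. If $b_k\ne0$, this and $S_k^0=0$ give $h_w(\pm\sqrt{b_k})=0$, which is impossible. So $b_k=0$ and $h_w(0)=0$.

\smallskip
\emph{Step 2: the function $\psi$.} Consider zeros with $L\to\infty$, and put $T=\re t$. Define a comparison function to be $TG$ on the lower junction plus $|a_j|^2s^2/2$ on its $j$-th cylinder, cut off near $s=1$. Define it in the same way on the upper junction, with $T-s$ in place of $s$. In the middle of the $j$-th cylinder both expressions equal
$$\tfrac12|a_j|^2s(s-T)+TG_j$$
up to an exponentially small error, with the same constant $G_j$. We glue them there.

By Step 1, $E=(1+o(1))\,2\pi T\sum\kappa_j|a_j|^2$. After multiplication by a factor $1+o(1)$, the comparison function therefore has the same point singularities as $\psi$. The difference has Laplacian $o(L)$ in $L^1$ and $O(1)$ in $L^\infty$. By \eqref{grad} its gradient is $o(L)$. Thus, up to additive constants, $(h,\psi/T)\to(\pm\re F,G)$ smoothly on compact subsets of each junction minus $\infty$. This proves (1).

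\smallskip
\emph{Step 3: injectivity.} Suppose that (2) fails along a sequence $L\to\infty$. The two points concerned lie on the same level $s$. After passing to a subsequence there are three cases.

If $s$ or $T-s$ is bounded, both points converge to points of one junction. These coincide, by Lemma \ref{junction}. Since $\zeta$ is locally injective except at $z=0$, the limit is $z=0$. This contradicts Lemma \ref{local} with $\eps_i=0$.

If $s\to-\infty$ or $s-T\to\infty$, both points lie on a circle in a cap, on which $h$ has small oscillation. They then have the same $\theta\bmod2\pi$, and so they coincide.

In the remaining case, $\min\{s,T-s\}\to\infty$. On the $j$-th cylinder, up to a constant independent of $j$,
$$\psi=\tfrac12|a_j|^2s(s-T)+o(L\min\{s,T-s\}).$$
As the $|a_j|$ are distinct, the two points lie on the same cylinder. On its level circle, $(\theta-\vartheta h,h)$ is $C^1$ close to a linear parametrization of a closed geodesic in the primitive class $(n_j,v_j)$. It is therefore injective.
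\end{proof}

\subsection{The eigenfunction}
From now on $L$ and $\mathcal B$ are fixed. Let $Q$ be large and put
$$\eps=1/Q,\qquad\vartheta_Q=\lfloor Q\vartheta\rfloor/Q,\qquad\eps^3\le\delta\le\eps^{1/2}.$$
The symbols $C$, $c$, $O$ and $o$ now refer to $Q\to\infty$. They are uniform in $N\ge3$, in $\delta$, and in $(\tau,b_1,b_2)\in\mathcal B$.

We identify all the cells with one smooth surface, continuously in the parameters. Fix a smooth map $\tilde h$ homotopic to $h$, constant on the caps and near the two points $w=0$. Replace $d\theta$ by $d\theta+(\vartheta_Q-\vartheta)\,d\tilde h$, and take the conformal structure defined by the new $d\zeta$. This change tends to zero in $C^\infty$, and we keep the functions $h$ and $\psi$ of the unperturbed cell. Now $\theta-\vartheta_Qh$ is well defined modulo $2\pi$.

Let $\hat\Sigma\to Y$ be the cyclic cover of degree $Q$ on which $e^{i\eps h}$ is single-valued. Since $Q\vartheta_Q\in\Z$, the function $x=\delta e^\zeta$ is single-valued and meromorphic on $\hat\Sigma$. It has $Q$ simple zeros, hence degree $Q$. Its ramification points are the lifts of the points $\pm\sqrt{b_k}$. Put $\Sigma=\{|x|<2\sqrt N\}$.

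We consider functions $V$ on $\Sigma$ such that $Ve^{-i\eps h}$ descends to $Y$. Let $\lambda$ be the least eigenvalue of \eqref{eig} in this class. Expressions such as $|V|^2$ descend to $Y$, and all integrals below are taken on $Y$. A prime denotes $\partial_s$. In the coordinate $\zeta$ the equation reads
\begin{equation}\label{eigz}
\Div(\mu\nabla V)+\lambda\mu\nu|x|^2V=0 .
\end{equation}
We record that $ds=d\phi/\sin\phi$ and $\nu|x|^2=N\sin^2\phi$. Writing $s_*$ for the value of $s$ on $\partial D_N$, we get
\begin{equation}\label{weight}
\int_s^{s_*}\mu\nu|x|^2=\mu\cos\phi,\qquad\mu'=-\frac{N-1}{N}\nu|x|^2\cos^{N-2}\phi,\qquad\cos^{N-2}\phi\le e^{-|x|^2/6}.
\end{equation}
In particular the total mass is $2\pi$, and the test function $e^{i\eps h}$ gives $\lambda\le C\eps^2$.

Fix $s_1\geq 2L$ so large that, on all the circles $\{s=\sigma\}$ with $|\sigma|\ge s_1$, the moduli of the non-constant Fourier coefficients of $h$ have sum less than $1/4$. Put $Y^0=\{s\le s_1\}$. This compact surface includes $P_0$.

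\begin{lem}\label{cap}
On a component of $\{s\ge s_1\}$, an eigenfunction has the form $V=\sum_{l\in\Z}c_lf_l(s)e^{il\theta}$, where $f_l=f_{-l}$ is real and $f_l(s_1)=1$. With $R=f_0$ and $\Lambda_l=f_l'(s_1)$,
$$0\le R'\le2\lambda R,\qquad\Lambda_0=(1+o(1))\lambda,$$
and for $l\ge1$,
$$0<f_l\le R,\qquad|f_l'|\le lR,\qquad-l\le\Lambda_l\le-l(1-C\delta).$$
\end{lem}

\begin{proof}
Each Fourier coefficient solves $(\mu f')'=\mu(l^2-\lambda\nu|x|^2)f$. Finite energy selects the solution which is regular at $s_*$. For $l=0$, the function $y=R'/R$ satisfies
$$\mu y=\lambda\mu\cos\phi+\int_s^{s_*}\mu y^2 .$$
By \eqref{weight}, $\int_s^{s_*}\mu\le C\mu(s)\log(1/\delta)$ for $s\ge s_1$. Since $\lambda\log(1/\delta)\to0$, a continuity argument starting from $s_*$ gives
$$0\le y-\lambda\cos\phi\le C\lambda^2\log(1/\delta).$$
This proves the statements on $R$, and also that $R\le C(1+|x|)$.

For $l\ge1$, the quotient $g=f_l/R$ solves $(\mu R^2g')'=l^2\mu R^2g$, and $\mu g'$ vanishes at $s_*$. It is therefore positive and decreasing, so $f_l\le R$ and $f_l'\le2\lambda f_l$. Differentiating $\mu(f_l'+lf_l)e^{-ls}$, we find
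$$\mu(f_l'+lf_l)(s)=\int_s^{s_*}\big(l|\mu'|+\lambda\mu\nu|x|^2\big)f_l\,e^{-l(\sigma-s)}\,d\sigma\ \ge0 .$$
For $s=s_1$ we have $e^{-l(\sigma-s)}\le C\delta/|x|$. By \eqref{weight} the integral is then at most $Cl\delta$.
\end{proof}

\begin{lem}\label{asym}
The eigenvalue $\lambda$ is simple, $\lambda\ge c\eps^2$, and $c_0\ne0$. Normalize $V$ by $c_0=1$ on a component of the upper cap where $e^{i\eps h}=1$ over $P_\infty$. Then on $Y^0$,
$$V=\exp(\eps^2\psi_Q+i\eps h_Q),\qquad h_Q=h+o(1),\qquad\psi_Q=\psi+\frac{E}{4\pi}s+\text{\rm const}+o(1)$$
in every $C^k$, with a bounded constant.
\end{lem}

\begin{proof}
Multiplying \eqref{eigz} by $\bar V$ and integrating over $Y^0$ gives
\begin{equation}\label{energy}
\int_{Y^0}\mu|\nabla V|^2+2\pi\mu(s_1)\sum_{l\ne0}|\Lambda_l||c_l|^2=2\pi\mu(s_1)\Lambda_0|c_0|^2+O(\lambda\delta^2)\int_{Y^0}|V|^2 ,
\end{equation}
where the last integral refers to a fixed smooth metric. With the Poincar\'e inequality for $|V|$, this yields $\int_{Y^0}|\nabla V|^2\le C\lambda|c_0|^2$. So $c_0\ne0$ for every eigenfunction, and $\lambda$ is simple.

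Take $c_0=1$. We may repeat each estimate with $s_1+1$ in place of $s_1$, so interior elliptic estimates apply up to $\{s=s_1\}$. Thus $\nabla V=O(\eps)$ in $C^k(Y^0)$, and $h_Q$ has bounded derivatives. Its periods are congruent to those of $h$ modulo $2\pi Q$, hence equal to them.

Next let $Z=(|V|^2-1)/\eps^2$. It satisfies
$$\Div(\mu\nabla Z)=2\eps^{-2}\mu\big(|\nabla V|^2-\lambda\nu|x|^2|V|^2\big),$$
and the right side is bounded in $C^k$. On $\{s=s_1\}$ we have $V=1+V_\perp$, with $V_\perp=O(\eps)$ of mean zero. So $Z=2\eps^{-2}\re V_\perp+O(1)$ in $C^1$ on this circle, and $Z$ has bounded mean there. Moreover $Z'=\Lambda_\perp Z+O(1)$ in $L^2$, where $\Lambda_\perp\le0$ multiplies the $l$-th mode by $\Lambda_l$ for $l\ne0$ and annihilates constants. Testing the equation with $Z$ bounds $Z$ in $W^{1,2}$, and hence in $C^k$.

Pass to a subsequence along which the parameters converge and $(h_Q,\psi_Q)\to(h_\infty,\psi_\infty)$. Then $\Delta h_\infty=0$ and $\Delta\psi_\infty=|\nabla h_\infty|^2$ on $Y^0$. Near $\{s=s_1\}$,
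$$\eps^{-1}\im V\to h_\infty,\qquad\eps^{-2}(\re V-1)\to\psi_\infty-\tfrac12h_\infty^2 .$$
Since $\Lambda_l\to-|l|$, the non-constant modes of these two harmonic limits decay as $s\to\infty$. The first limit has no constant mode. So $h_\infty$ extends harmonically over $P_\infty$ and equals $h$. The function $\psi_\infty$ extends with at most a logarithmic singularity at $P_\infty$. As $\Delta s=2\pi(\delta_{P_0}-\delta_{P_\infty})$, it equals $\psi+Es/4\pi$ up to a constant. Finally, \eqref{energy} and $E\geq c$ give $\lambda\ge c\eps^2$.
\end{proof}

Since $\lambda$ is simple, the normalized eigenfunction depends continuously on $(\tau,b_1,b_2,\delta)$.

\subsection{The branch points}
Consider the weighted Hopf differential $\Phi\,d\zeta^2$, where $\Phi=\mu\,\partial_\zeta V\,\partial_\zeta\bar V$. Near the point $w=0$ of the $k$-th junction we write it as $\Phi_k\,dw^2$, with $\Phi_k$ smooth.

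\begin{lem}\label{balance}
For $Q$ large and every $N\ge3$, the parameters can be chosen so that, for $k=1,2$, either $b_k\ne0$ and $\Phi_k(\pm\sqrt{b_k})=0$, or $b_k=0$ and $\Phi_k(0)=\partial_w\Phi_k(0)=0$. As $Q\to\infty$, the points $(\tau,b_1,b_2)$ so chosen accumulate only at zeros of $\mathcal F_L$.
\end{lem}

\begin{proof}
Equation \eqref{eigz} gives $8\partial_{\bar\zeta}\Phi=-\mu'|\nabla V|^2-2\lambda\mu\nu|x|^2\partial_\zeta|V|^2$. Hence
$$J(\sigma)=4\int_{\{s=\sigma\}}\Phi\,d\theta+\int_{\{s<\sigma\}}\big(\mu'|\nabla V|^2+\lambda\mu\nu|x|^2\partial_s|V|^2\big)\,ds\,d\theta$$
is constant between the levels of the ramification points, and it vanishes below them. By Stokes' theorem, its total jump across the $k$-th junction is
$$\pm8\pi\,\frac{\Phi_k(\sqrt{b_k})-\Phi_k(-\sqrt{b_k})}{2\sqrt{b_k}},$$
or $\pm8\pi\,\partial_w\Phi_k(0)$ if $b_k=0$. Put $S_k=\Phi_k(\sqrt{b_k})+\Phi_k(-\sqrt{b_k})$. It suffices to solve
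$$J(L/2)=S_1=S_2=0,\qquad J(s_1)=0.$$
By Lemma \ref{asym}, $\eps^{-2}(J(L/2),S_1,S_2)\to\mathcal F_L$ uniformly. By Lemma \ref{cap},
$$J(s_1)=2\pi\mu(s_1)\sum_{l\in\Z}(\Lambda_l^2-l^2)|c_l|^2+\int_{Y^0}\mu'|\nabla V|^2+O(\delta^2\eps^3).$$
This number is real. The term $l=0$ is comparable to $\eps^4$. The other terms have sum in $[-C\delta\eps^2,0]$, and the integral is comparable to $-\delta^2\eps^2$. Therefore $J(s_1)>0$ for $\delta=\eps^3$, and $J(s_1)<0$ for $\delta=\eps^{1/2}$. The map
$$(J(L/2),S_1,S_2,J(s_1)):\ \mathcal B\times[\eps^3,\eps^{1/2}]\to\C^3\times\R$$
thus has nonzero degree, and so it has a zero.
\end{proof}

We fix such parameters. Extend $R$ by $1$ to $\{s\le s_1\}$, and lift the fixed smooth metric of $Y$ to $\Sigma$.

\begin{lem}\label{embed}
For $Q$ large and every $N\geq3$:
\begin{enumerate}
\item $|b_k|\ge c\eps^2$, and at each of the points $\pm\sqrt{b_k}$ one of $V_w,V_{\bar w}$ vanishes while the other has modulus at least $c\eps^2$;
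\item $|V(p)-V(p')|\ge c\eps^2R\min\{1,\dist(p,p')\}$ whenever $x(p)=x(p')$.
\end{enumerate}
\end{lem}

\begin{proof}
It is enough to argue along sequences $Q\to\infty$, with $N$ arbitrary, for which the parameters converge to a zero of $\mathcal F_L$. Proposition \ref{cell} applies to the limit cell. The term $Es/4\pi$ in Lemma \ref{asym} affects neither transversality nor injectivity.

Near $w=0$ we have
$$\partial_wV=i\eps V(\partial_wh_Q-i\eps\partial_w\psi_Q),\qquad\partial_w\bar V=-i\eps\bar V(\partial_wh_Q+i\eps\partial_w\psi_Q).$$
The function $\partial_wh_Q$ converges in $C^1$ to $Aw+O(w^2)$, so it has a unique zero $w_0$ near $0$. Likewise each of the two brackets has a unique zero near $0$, located at
$$w_0\pm\frac{i\eps B}{2A}+o(\eps).$$
At the zero of one bracket, the other has modulus $(1+o(1))\eps|B|$. These two distinct points are the only zeros of $\Phi_k$ near $0$, and $\partial_w\Phi_k\ne0$ at both. By Lemma \ref{balance}, $b_k\neq0$ and the two points are $\pm\sqrt{b_k}$. Consequently
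\begin{equation}\label{b}
w_0=o(\eps),\qquad b_k=-\frac{\eps^2B^2}{4A^2}+o(\eps^2),
\end{equation}
and (1) follows.

For (2), consider first the region $|s|\ge s_1$. Each of the two caps has $Q$ lifts, and $x$ is injective on each lift. By Lemmas \ref{cap} and \ref{asym} and the choice of $s_1$, on the $j$-th lift $V/R$ stays within $\eps$ of $c_*e^{2\pi ij\eps}$, where $c_*$ depends only on the cap and $|c_*|=1+o(1)$. This gives (2) in that region.

Suppose now that (2) fails along a sequence with $|s|\le s_1$, so that the ratio of $|V(p)-V(p')|$ to $\eps^2\min\{1,\dist(p,p')\}$ tends to zero. Then $\psi_Q(p)-\psi_Q(p')=o(1)$ and $h_Q(p)-h_Q(p')\in2\pi Q\Z+o(1)$. Also $x(p)=x(p')$ and $Q\vartheta_Q\in\Z$. So the limits of the projections of $p$ and $p'$ to $Y$ have the same image under the map in Proposition \ref{cell}(2), and they coincide.

Thus $p'$ is close to a deck translate of $p$. A nontrivial deck transformation changes $h_Q$ by $2\pi j$ with $j\notin Q\Z$, so $\dist(p,p')\to0$. Since $x$ takes the same value at $p$ and $p'$, their common limit is one of the points $w=0$. There we have
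$$\psi_Q(p)-\psi_Q(p')=o(|w-w'|),\qquad h_Q(p)-h_Q(p')=o(\eps|w-w'|).$$
In view of \eqref{b}, this contradicts Lemma \ref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $Q$ large. For each $N\ge3$, take $\Sigma$, $V$ and $\lambda$ with the parameters of Lemma \ref{balance}. We check the hypotheses of Proposition \ref{crit}. The constants may now depend on $Q$, but not on $N$. We replace $R$ by a comparable function, smoothed near $s=s_1$.

There are $4Q$ ramification points. Hypothesis (a) follows from Lemmas \ref{asym} and \ref{embed}(1), since $\delta\ge\eps^3$ and $|b_k|\ge c\eps^2$. Hypothesis (b) follows from Lemma \ref{asym} on $Y^0$. On the upper caps it follows from Lemma \ref{cap}, because $\sum(1+|l|)|c_l|\le C$ and $|x|\ge\delta$ there. Hypothesis (c) follows from Lemma \ref{embed}(2), since $x$ is uniformly locally injective away from its ramification points.

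For all large $N$ we therefore obtain a non-constant homogeneous Dirichlet minimizing function $\R^{N+2}\to\QQ_Q(\R^2)$. By \eqref{beta} its degree satisfies $0<\beta\le\lambda\le C/Q^2$, where $C$ depends only on the fixed choice of $L$ and $\mathcal B$. It remains minimizing with values in $\QQ_Q(\R^n)$ for $n\geq2$, since orthogonal projection onto $\R^2$ does not increase the energy.
\end{proof}

\end{document}
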